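\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,url}
\usepackage[margin=1in]{geometry}

\newtheorem*{iconjecture}{Intermediate Conjecture}
\newtheorem*{gsconjecture}{Generic Strong Conjecture}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Park}{{\mathsf{Park}}}
\newcommand{\symm}{{\mathfrak{S}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\AAA}{{\mathbb{A}}}
\newcommand{\RRR}{{\mathcal{R}}}
\newcommand{\EEE}{{\mathcal{E}}}
\newcommand{\ee}{{\mathbf{e}}}
\newcommand{\ww}{{\mathbf{w}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{A short proof of the generic parking conjecture}
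\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The parking conjectures of Armstrong, Reiner, and Rhoades compare the noncrossing parking functions of an irreducible real reflection group with the fixed points of an equivariant polynomial map. Rhoades proved their generic form in types ABCDI. We replace his argument with B\'ezout's Theorem, one projection, and a count of pointed noncrossing partitions. We also give a case-free way to finish, which uses neither Cherednik algebras nor any previously known case of the conjectures, and which covers the exceptional types.
\end{abstract}

\maketitle

\section{Introduction}

This paper gives a short proof of the main theorem of Rhoades \cite{Evidence}, which describes the fixed points of a generic equivariant polynomial map in terms of noncrossing partitions. We first sketch the setting; the definitions are in Section~\ref{Background}.

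The $(m+1)^{m-1}$ classical parking functions of length $m$ are permuted by the symmetric group $\symm_m$. Armstrong, Reiner, and Rhoades \cite{ARR} attached two analogs of this set to an irreducible real reflection group $W$, and Rhoades \cite{Fuss} extended both to a Fuss parameter $k \geq 1$. Write $V$ for the reflection representation and $h$ for the Coxeter number. The first analog, $\Park^{NC}_W(k)$, is built from chains of noncrossing partitions. The second, $V^\Theta(k)$, is the fixed scheme of a $W$-equivariant map $\Theta: V \to V$ of degree $kh+1$ which vanishes only at the origin. The group $G = W \times \ZZ_{kh}$ acts on both.

The Intermediate Conjecture predicts that for some $\Theta$ the scheme $V^\Theta(k)$ is reduced and isomorphic to $\Park^{NC}_W(k)$ as a $G$-set. The Generic Strong Conjecture predicts that it is reduced for generic $\Theta$, and that the isomorphism holds whenever it is reduced.

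\begin{theorem}[Rhoades \cite{Evidence}]
\label{main}
The Generic Strong Conjecture holds in types ABCDI for all $k \geq 1$.
\end{theorem}

Rhoades obtains this by combining the Intermediate Conjecture in types BCDI, known from \cite{Fuss}, with the following two results.

\begin{theorem}[Rhoades \cite{Evidence}]
\label{equivalence}
For every $W$ and $k$, each of the Intermediate and Generic Strong Conjectures implies the other.
\end{theorem}

\begin{theorem}[Rhoades \cite{Evidence}]
\label{typeA}
The Intermediate Conjecture holds in type A for all $k \geq 1$.
\end{theorem}

Our proofs of both rest on the formula
\[
|V^\Theta(k)^H| = (kh+1)^{\dim V^H},
\]
valid for every reduced locus and \emph{every} subgroup $H \leq G$. These numbers determine the $G$-set and do not depend on $\Theta$, so there is no need to deform one locus into another. In type A, a parking function cuts a disc into $kh+1$ faces. Choosing a face turns it into a fixed point of the coordinatewise power map, and the same formula follows for $\Park^{NC}_W(k)$. Counting with B\'ezout's Theorem and comparing fixed sets are ideas already present in \cite{Evidence}, where they are applied to an explicit list of stabilizers. The encoding of noncrossing partitions by first elements and block sizes goes back to Edelman \cite{Edelman} and Reiner \cite{Reiner}.

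This short route quotes two inputs that \cite{Evidence} also quotes: the types BCDI, and a theorem of Etingof from the theory of Cherednik algebras. We then remove both, by an argument which does not distinguish between types.

\begin{theorem}
\label{uniform}
The Generic Strong Conjecture holds for every irreducible real reflection group and all $k \geq 1$.
\end{theorem}

For this we write down one $\Theta$ explicitly. Its fixed points turn out to be the values at $0$ of certain algebraic functions of one variable, whose monodromies are factorizations of a Coxeter element. Liouville's Theorem shows that the monodromy determines the function, and Riemann--Roch shows that every length-additive factorization occurs.

To our knowledge Theorem~\ref{uniform} is new in the exceptional types. The case-by-case results of Stack \cite{Stack}, for example, omit $E_7$ and $E_8$. It implies the Weak Conjecture of \cite{ARR, Fuss}, and hence the case-free Fuss--Catalan enumeration and cyclic sieving discussed there.

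The setting of this second argument is borrowed. The matrix $U$ of Section~\ref{Uniform} comes from work of Saito \cite{Saito}. Up to normalization it is multiplication by the Euler field in Dubrovin's Frobenius structure on $V/W$ \cite{Dubrovin}, and our $\Theta$ lifts a power of that field. Reading factorizations off lines in $V/W$ is due to Bessis \cite{Bessis}, and Lemmas~\ref{lift} and \ref{solve} amount to a case of his trivialization theorem. We prove them directly, without the enumeration on which the earlier proof depends (see \cite{DouLL}). A reformulation of the parking conjecture in Bessis' framework was proposed by Gordon and Ripoll, as reported in \cite{DouPark}.

In {\bf Section~\ref{Background}} we fix notation and state the conjectures. {\bf Section~\ref{Marks}} proves Theorem~\ref{equivalence}. {\bf Section~\ref{Symmetric}} proves Theorems~\ref{typeA} and \ref{main}. {\bf Section~\ref{Uniform}}, which is independent of Section~\ref{Symmetric}, proves Theorem~\ref{uniform}. No result proved in \cite{Evidence} is used.

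\section{Background}
\label{Background}

\subsection{Group actions}
We write $\mathcal S^H$ for the set of points of $\mathcal S$ fixed by $H$, and $\mu_N$ for the group of $N^{th}$ roots of unity. \emph{Burnside's theorem on marks} \cite[Chapter XII]{Burnside} says that two finite sets $\mathcal S, \mathcal T$ acted on by a finite group $G$ are isomorphic if and only if $|\mathcal S^H| = |\mathcal T^H|$ for all subgroups $H \leq G$.

\subsection{Reflection groups}
Let $W \subset O_n(\mathbb R)$ be a finite irreducible reflection group acting on $V = \CC^n$, with positive roots $\Phi^+$, and let $\langle\,,\rangle$ be the standard bilinear form. Fix a Coxeter element $c$, of order $h$. Let $\ell(w)$ be the least number of reflections with product $w$. A \emph{flat} is an intersection of reflecting hyperplanes, $W_X$ is the pointwise stabilizer of the flat $X$, and $X(x)$ is the smallest flat containing $x$. We call $x$ \emph{regular} if $X(x) = V$.

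Section~\ref{Uniform} uses the following classical facts; see \cite[Chapters 1 and 3]{Humphreys}, \cite{Steinberg}, and \cite{Carter}.
\begin{enumerate}
\item[(W1)] The ring $\CC[V]^W$ is freely generated by homogeneous $f_1, \dots, f_n$ of degrees $d_1 \leq \dots \leq d_{n-1} < d_n = h$, all at least $2$. The map $f = (f_1, \dots, f_n) : V \to \CC^n$ is proper and its fibers are the $W$-orbits. The determinant of $J = (\partial f_i/\partial x_j)$ is a nonzero multiple of $\prod_{\alpha \in \Phi^+} \langle \alpha, x\rangle$, of degree $nh/2$.
\item[(W2)] The stabilizer of $x$ is $W_{X(x)}$, and the image of $J(x)^\top$ is $X(x)$.
\item[(W3)] The fixed space $V^w$ is a flat of codimension $\ell(w)$, and $\ell(c) = n$.
\item[(W4)] The eigenvalue $e^{-2\pi i/h}$ of $c$ is simple, with a regular eigenvector $p$.
\end{enumerate}
Since $f(cp) = f(p)$, we have $f_i(p) = 0$ for $i<n$. We scale $p$ so that $f(p) = \ee := (0, \dots, 0, 1)$.

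\subsection{Parking loci}
Fix $k \geq 1$, a generator $g$ of $\ZZ_{kh}$, and $\zeta = e^{2\pi i/kh}$. The group $G = W \times \ZZ_{kh}$ acts on $V$, with $g$ acting as the scalar $\zeta$. Let $\AAA = \Hom_{\CC[W]}(V^*, \CC[V]_{kh+1})$ be the space of $W$-equivariant homogeneous polynomial maps $\Theta: V \to V$ of degree $kh+1$. Since $\zeta^{kh+1} = \zeta$, these maps commute with all of $G$.

We call $\Theta$ an \emph{h.s.o.p.} if $\Theta^{-1}(0) = \{0\}$. Its \emph{parking locus} $V^\Theta(k)$ is then the finite scheme defined by $\Theta(x) = x$. It is reduced exactly when every fixed point $x$ is \emph{simple}, meaning that $d\Theta_x - I$ is invertible. Let $\RRR \subseteq \AAA$ be the set of h.s.o.p.'s with reduced parking locus.

\subsection{Noncrossing parking functions}
Given $\ww = (w_1, \dots, w_k) \in W^k$, define $a \in W$ and extend $\ww$ to all integer indices by
\[
c = a\, w_1 \cdots w_k, \qquad w_{j+k} = c^{-1} w_j c.
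\]
In particular $w_0 = c w_k c^{-1}$. Call $\ww$ \emph{additive} if $\ell(a) + \ell(w_1) + \dots + \ell(w_k) = n$.

\begin{defn}
The set $\Park^{NC}_W(k)$ consists of the pairs $[w, \ww]$ with $\ww$ additive and $w \in W/W_{V^a}$. The group $W$ acts by left multiplication on $w$, and
\begin{equation}
\label{rotation}
g.[w, (w_1, \dots, w_k)] = [w w_0^{-1}, (w_0, \dots, w_{k-1})].
\end{equation}
\end{defn}

This is the definition of \cite{Fuss, Evidence} written in terms of factorizations. The noncrossing flats used there are $X_i = V^{a w_1 \cdots w_{i-1}}$, and the element $u_k c^{-1} = c w_k^{-1} c^{-1}$ appearing in the action there is our $w_0^{-1}$.

\subsection{The conjectures}

\begin{iconjecture}
Some $\Theta \in \RRR$ satisfies $V^\Theta(k) \cong_G \Park^{NC}_W(k)$.
\end{iconjecture}

\begin{gsconjecture}
The set $\RRR$ contains a nonempty Zariski open subset of $\AAA$, and every $\Theta \in \RRR$ satisfies $V^\Theta(k) \cong_G \Park^{NC}_W(k)$.
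\end{gsconjecture}

\section{Marks of parking loci}
\label{Marks}

The results of this section hold in all types. We state the basic count for an arbitrary module, since we will also need it for the permutation representation of the symmetric group.

\begin{lemma}
\label{bezout}
Let $E$ be a finite-dimensional $\CC[G]$-module and let $\Theta: E \to E$ be a $G$-equivariant homogeneous polynomial map of degree $kh+1$. Suppose that $\Theta^{-1}(0) = \{0\}$ and that all fixed points of $\Theta$ are simple. For every $H \leq G$, exactly $(kh+1)^{\dim E^H}$ of these fixed points lie in $E^H$.
\end{lemma}

\begin{proof}
By equivariance, $\Theta$ maps the subspace $E^H$ to itself. The system $\Theta(x) = z^{kh} x$ on $\PP(E^H \oplus \CC)$ consists of $\dim E^H$ equations of degree $kh+1$ and has no solution with $z = 0$. Its solutions with $z=1$ are simple, because $d\Theta_x - I$ remains injective on $E^H$. Apply B\'ezout's Theorem.
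\end{proof}

The same homogenization takes care of genericity.

\begin{lemma}
\label{open}
The set $\RRR$ is Zariski open in $\AAA$.
\end{lemma}

\begin{proof}
Consider the closed subset of $\AAA \times \PP(V \oplus \CC)$ defined by
\[
\Theta(x) = z^{kh} x, \qquad z \det(d\Theta_x - z^{kh} I) = 0.
\]
Its points with $z = 0$ record the nonzero zeros of $\Theta$, and its points with $z = 1$ record the fixed points which are not simple. Its projection to $\AAA$ is therefore $\AAA - \RRR$. Projection along a projective space is a closed map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equivalence}]
By Lemma~\ref{bezout} and Burnside's theorem, the $G$-sets $V^\Theta(k)$ for $\Theta \in \RRR$ are all isomorphic. If the Intermediate Conjecture holds, they are all isomorphic to $\Park^{NC}_W(k)$, and the open set $\RRR$ is nonempty. The converse is immediate.
\end{proof}

\begin{remark}
Genericity cannot be dropped. In type $B_2$ with $k=2$, take
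\[
\Theta(x,y) = (x^9 + x^7y^2 + xy^8,\ y^9 + x^2y^7 + x^8y).
\]
A zero with $xy \neq 0$ would satisfy both $x^4 = y^4$ and $y^2 = -2x^2$, and it follows that $\Theta$ is an h.s.o.p. Its derivative at the fixed point $(1,0)$ is $\mathrm{diag}(9,1)$, so its parking locus is not reduced.
\end{remark}

\section{Parking on the symmetric group}
\label{Symmetric}

In this section $W = \symm_m$ and $N = kh = km$. We use the standard picture of $\Park^{NC}_W(k)$ from \cite{Fuss}. An element is a noncrossing partition of $N$ points on a circle, with the labels $1, \dots, m$ distributed among its blocks so that a block with $r$ labels has $kr$ points. The group $W$ permutes the labels and $g$ rotates by one step. We take the points to be $\mu_N$, so that $g$ multiplies by $\zeta$.

Thicken the points to equal short arcs, and draw each block as the convex hull of its arcs. A block has as many bounding chords as points, so there are $N$ disjoint chords in all. If the arcs are short enough, no chord passes through the center. The chords cut the disc into $N+1$ convex \emph{faces}, some of which are the blocks.

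A \emph{pointed} partition is one with a chosen face, the \emph{root}. A block other than the root is separated from the root by exactly one of its chords. Reading counterclockwise from that chord gives the block a \emph{first element}. To a pointed parking function we assign the vector $x \in \CC^m$ in which $x_i$ is the first element of the block labeled $i$, or $x_i = 0$ if this block is the root.

\begin{lemma}
\label{pointed}
This assignment is a $G$-equivariant bijection from pointed parking functions to $(\mu_N \cup \{0\})^m$.
\end{lemma}

\begin{proof}
Equivariance is clear. A vector $x$ prescribes the labels, first elements, and sizes of the non-root blocks. So it suffices to prove the following. Let $C$ be a finite subset of the circle, and give some points $b \in C$ positive sizes $s_b$ with $\sum s_b \leq |C|$. Then exactly one pointed noncrossing partition of $C$ has non-root blocks with precisely these first elements and sizes.

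We induct on the number of points $b$. If there are none, the root is the single block $C$, or the whole disc when $C$ is empty. Otherwise cut $C$ into intervals, each beginning at one of the points $b$. Since $\sum s_b \leq |C|$, for some $b$ the interval beginning at $b$ has at least $s_b$ points. Let $I$ consist of the first $s_b$ of them. The block beginning at $b$ must be $I$, since the earliest point of $I$ it skipped would be the first element of another non-root block. Deleting $I$ is now a bijection onto the solutions of the remaining problem on $C - I$.
\end{proof}

To count ordinary parking functions, we forget the root.

\begin{proposition}
\label{marksA}
For every $H \leq G$ we have $|\Park^{NC}_W(k)^H| = (N+1)^{\dim V^H}$.
\end{proposition}

\begin{proof}
The set $(\mu_N \cup \{0\})^m$ is the fixed set of the map $(x_i) \mapsto (x_i^{N+1})$ on $\CC^m = V \oplus \CC(1, \dots, 1)$, and these fixed points are simple. By Lemmas~\ref{bezout} and \ref{pointed}, the group $H$ fixes $(N+1)^{\dim (\CC^m)^H}$ pointed parking functions.

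If $H \leq W$, then $H$ fixes all $N+1$ faces of each parking function that it fixes, and $\dim (\CC^m)^H = \dim V^H + 1$. Otherwise $H$ acts on the disc by a nontrivial group of rotations. In a parking function fixed by $H$, the face containing the center is then fixed, and by convexity no other face is. In this case $\dim (\CC^m)^H = \dim V^H$. The formula follows in both cases.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{typeA} and \ref{main}]
Etingof's theorem \cite[Section 12]{ARR} states that $\RRR$ is nonempty. For $\Theta \in \RRR$ in type A, Lemma~\ref{bezout}, Proposition~\ref{marksA}, and Burnside's theorem give $V^\Theta(k) \cong_G \Park^{NC}_W(k)$. This is Theorem~\ref{typeA}. The Intermediate Conjecture in types BCDI is proved in \cite[Sections 5--7]{Fuss}, so Theorem~\ref{equivalence} yields Theorem~\ref{main}.
\end{proof}

\section{Parking in all types}
\label{Uniform}

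We return to an arbitrary $W$ and prove the Intermediate Conjecture from (W1)--(W4). We will define a subset $Z \subset V$ by a condition on eigenvalues, identify it with $\Park^{NC}_W(k)$, and then recognize it as a reduced parking locus.

\subsection{An equivariant matrix}
Let $M = JJ^\top$. A flat $X$ is defined over $\mathbb R$, so $V = X \oplus X^\perp$. By (W2), the matrix $J(x)$ therefore maps $X(x)$ isomorphically onto the image of $M(x)$.

The entry $M_{ij}$ is invariant of degree $d_i + d_j - 2 < 2h$. Hence $M = f_n A + B$, where $A$ and $B$ involve only $f_1, \dots, f_{n-1}$. As $\det M$ has degree $nh$, its coefficient $\det A$ of $f_n^n$ is a constant, namely $\det M(p) \neq 0$. We may thus define polynomial matrices
\[
U = -MA^{-1}, \qquad L = -J^\top A^{-1} J.
\]
They have the same characteristic polynomial, and $JL = UJ$. We have $L(wx) = wL(x)w^{-1}$, and $L$ is homogeneous of degree $h$ because $(A^{-1})_{ij}$ has degree $h + 2 - d_i - d_j$. Consequently
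\[
\Theta(x) := L(x)^k x
\]
belongs to $\AAA$. Put $S = \{0\} \cup \mu_k$ and
\[
Z := \{x \in V : \text{all eigenvalues of $U(x)$ lie in $S$}\}.
\]
If $f(y) = f(x) + t\ee$, then $M(y) = (t - U(x))A(x)$. Comparing ranks gives
\begin{equation}
\label{corank}
\codim X(y) = \dim \ker (t - U(x)) \qquad \text{whenever } f(y) = f(x) + t\ee.
\end{equation}

The next lemma says that the vector field $\phi(L)x$ moves each eigenvalue $u$ with velocity $hu\phi(u)$. In the language of \cite{Dubrovin}, it is the formula for powers of the Euler field in canonical coordinates.

\begin{lemma}
\label{motion}
For polynomials $\phi$ and $\psi$, the derivative of $\tr \psi(L)$ at $x$ in the direction $\phi(L(x))x$ is the value at $x$ of $h \tr\big(L\,\phi(L)\,\psi'(L)\big)$.
\end{lemma}

\begin{proof}
Write $\partial$ for the row vector of partial derivatives with respect to $f_1, \dots, f_n$, and let $\rho = (\partial \log \det M)\, M$. By (W1),
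\[
\rho_j = \langle \nabla \log \det M, \nabla f_j \rangle = 2 \sum_{\alpha \in \Phi^+} \frac{\langle \alpha, \nabla f_j\rangle}{\langle \alpha, x \rangle}.
\]
Each numerator vanishes where its denominator does. So $\rho_j$ is an invariant polynomial of degree less than $h$, and does not involve $f_n$. Replacing $f_n$ by $f_n + t$ in the definition of $\rho$ now gives
\[
\partial \log\det(t - U) = \rho A^{-1} (t-U)^{-1}.
\]
Let $\sigma_m = \frac1m \tr U^m = \frac1m \tr L^m$ for $m \geq 1$. Expanding at $t = \infty$ shows that $\partial \sigma_m = -\rho A^{-1} U^{m-1}$, so $(\partial \sigma_m) U^j = \partial \sigma_{m+j}$. The derivative of $\sigma_m$ in the direction $L^j x$ is therefore
\[
(\partial\sigma_m) J L^j x = (\partial \sigma_{m+j}) Jx = h \tr L^{m+j},
\]
by Euler's identity. This proves the lemma for monomials, and it follows in general by linearity.
\end{proof}

\subsection{Factorizations as monodromy}
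Let $\omega = \zeta^h = e^{2\pi i/k}$. For $j \in \ZZ$ let $\Sigma_j$ be the sector $2\pi j/k < \arg t < 2\pi(j+1)/k$, on which $t^{1/h}$ is defined using this value of the argument. Thus $\Sigma_{j+k}$ and $\Sigma_j$ are the same subset of $\CC$, but their branches of $t^{1/h}$ differ by the factor $e^{2\pi i/h}$.

\begin{defn}
A \emph{section of type} $\ww \in W^k$ is a sequence $v$ of holomorphic maps $v_j : \Sigma_j \to V$, bounded on bounded sets, such that
\begin{enumerate}
\item[(a)] $v_{j+k} = c^{-1} v_j$, and
\item[(b)] across the ray $\arg t = 2\pi j/k$, the map $v_{j-1}$ continues analytically to $v_j$ where $|t| > 1$, and to $w_j v_j$ where $0 < |t| < 1$.
\end{enumerate}
It is \emph{normalized} if $v_j(t) = t^{1/h} p + o(1)$ as $t \to \infty$.
\end{defn}

Continuing $v_0$ counterclockwise around $0$ produces $w_1 \cdots w_k c^{-1} v_0 = a^{-1} v_0$. The monodromy around $\omega^j$ is $w_j^{\pm 1}$. A bounded holomorphic function with finite monodromy around a puncture has a Puiseux expansion there. So the $v_j$ have limits at the adjacent points of $S$, and
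\begin{equation}
\label{limits}
v_0(0) \in V^a, \qquad v_j(\omega^j) \in V^{w_j}, \qquad v_{j-1}(0) = w_j v_j(0).
\end{equation}
By invariance and boundedness, the maps $f(v_j(t))$ glue to an entire function $f(v(t))$. We say that $v$ \emph{lies over} $x \in V$ if $f(v(t)) = f(x) + t\ee$.

\begin{lemma}
\label{squeeze}
If a section $v$ of type $\ww$ lies over $x$, then $\ww$ is additive, $X(v_0(0)) = V^a$, and $U(x)$ is diagonalizable with all eigenvalues in $S$.
\end{lemma}

\begin{proof}
By (W3), \eqref{limits}, and \eqref{corank},
\begin{align*}
n = \ell(c) \leq \ell(a) + \sum_{j=1}^k \ell(w_j)
&\leq \codim X(v_0(0)) + \sum_{j=1}^k \codim X(v_j(\omega^j)) \\
&= \sum_{s \in S} \dim\ker(s - U(x)) \leq n.
\end{align*}
Equality holds throughout, which gives the three assertions.
\end{proof}

The next two lemmas match normalized sections first with orbits in $Z$, and then with additive tuples.

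\begin{lemma}
\label{lift}
Exactly one normalized section lies over each $x \in Z$, and its type is uniquely determined.
\end{lemma}

\begin{proof}
By \eqref{corank}, the solutions $v$ of $f(v) = f(x) + t\ee$ are regular for $t \notin S$. They form a principal $W$-covering of $\CC - S$, and they are bounded for bounded $t$ because $f$ is proper.

For large $t$, substitute $v = t^{1/h} y$. The equations become $f_i(y) = \delta_{in} + f_i(x) t^{-d_i/h}$. Since $f$ is locally invertible at $p$, they have a unique solution $y$ near $p$. It is holomorphic in $t^{-1/h}$ and equals $p + O(|t|^{-2/h})$. Hence on each $\Sigma_j$ exactly one sheet $v_j$ of the covering is $t^{1/h}p + o(1)$.

This uniqueness gives (a), since $c^{-1} p = e^{2\pi i/h}p$, and it gives (b) for $|t|>1$. For $|t|<1$, the continuation of $v_{j-1}$ is a sheet over $\Sigma_j$, so it is $w_j v_j$ for a unique $w_j \in W$. Condition (a) forces $w_{j+k} = c^{-1} w_j c$.
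\end{proof}

\begin{lemma}
\label{solve}
For each additive $\ww$ there is exactly one normalized section $v$ of type $\ww$. It lies over $v_0(0)$.
\end{lemma}

\begin{proof}
If a section $v$ tends to $0$ at infinity, then $f(v) = 0$ by Liouville's Theorem, so $v = 0$. Applied to the difference of two normalized sections, this proves uniqueness.

For existence, rules (a) and (b) define a flat bundle of rank $n$ on $\CC - S$. Extend it to a vector bundle $\EEE$ on $\PP^1$ by allowing the holomorphic sections which are bounded near $S$ and are $O(|t|^{1/h})$ near $\infty$. (This is Deligne's extension, modified at $\infty$.) At a puncture with local coordinate $z$, a basis of $\EEE$ consists of the sections $z^\lambda y$. Here $y$ runs over an eigenbasis of the local monodromy, with eigenvalue $e^{2\pi i \lambda}$. The exponent $\lambda$ lies in $[0,1)$ at points of $S$, and in $[-\frac1h, 1 - \frac1h)$ at $\infty$.

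For a real matrix $w \in W$, the nonzero exponents in $[0,1)$ are symmetric under $\lambda \mapsto 1 - \lambda$, so they sum to $\ell(w)/2$. By additivity, the exponents at the points of $S$ have total $n/2$. At $\infty$ the monodromy is $c^{\pm1}$, and by (W4) exactly one exponent is lowered from $1 - \frac1h$ to $-\frac1h$. The total there is $n/2 - 1$. Squared determinants are single-valued, so $(\det \EEE)^{\otimes 2}$ is the sheaf of functions having order at least $2\sum\lambda$ at each puncture. Hence $\deg \EEE = 1 - n$, and Riemann--Roch gives
\[
\dim H^0(\PP^1, \EEE) \geq \deg \EEE + n = 1.
\]

Let $v$ be a nonzero global section, and expand $v_j = t^{1/h} y_1 + y_0 + o(1)$ at infinity. Condition (a) gives $y_0 \in V^c = 0$ and $y_1 \in \CC p$. By the first paragraph $y_1 \neq 0$, so a multiple of $v$ is normalized.

Finally, for normalized $v$ the entire function $f_i(v(t))$ is $O(|t|^{d_i/h})$. It is therefore constant for $i<n$, while $f_n(v(t)) = t + o(|t|)$ equals $t$ plus a constant. Setting $t = 0$ shows that $v$ lies over $v_0(0)$.
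\end{proof}

\begin{proposition}
\label{bijection}
Set $\Psi[w, \ww] = w\, v_0(0)$, where $v$ is the normalized section of type $\ww$. Then $\Psi$ is a $G$-equivariant bijection $\Park^{NC}_W(k) \to Z$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{squeeze}--\ref{solve}, sending $\ww$ to the orbit of $v_0(0)$ is a bijection from additive tuples to $Z/W$. The stabilizer of $v_0(0)$ is $W_{V^a}$, by Lemma~\ref{squeeze} and (W2). So $\Psi$ is well defined, bijective, and $W$-equivariant.

The maps $\tilde v_j(t) = \zeta\, v_{j-1}(\omega^{-1}t)$ form the normalized section of type $(w_0, \dots, w_{k-1})$. By \eqref{limits} we have $\tilde v_0(0) = \zeta w_0 v_0(0)$. Now \eqref{rotation} gives $\Psi(g.[w,\ww]) = w w_0^{-1} \tilde v_0(0) = \zeta\, \Psi[w,\ww]$.
\end{proof}

\subsection{The parking locus}
It remains to compare $Z$ with the map $\Theta(x) = L(x)^k x$.

\begin{proposition}
\label{locus}
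The map $\Theta$ lies in $\RRR$, and $V^\Theta(k) = Z$.
\end{proposition}

\begin{proof}
Let $x \in Z$. By Lemmas~\ref{squeeze} and \ref{lift}, the matrix $U = U(x)$ is diagonalizable with eigenvalues in $S$. So $U^k$ is the identity on the image of $U$, which is the image $J X(x)$ of $M$. It follows that $J\Theta(x) = U^k Jx = Jx$. Both $x$ and $\Theta(x)$ lie in $X(x)$, by (W2), and $J$ is injective there. Hence $\Theta(x) = x$.

Conversely, suppose $\Theta(x) = \epsilon x$ with $\epsilon \in \{0,1\}$. Lemma~\ref{motion} with $\phi(u) = u^k - \epsilon$ gives $\tr L^m(L^k - \epsilon) = 0$ at $x$ for all $m \geq 1$. By the Vandermonde determinant, every nonzero eigenvalue $u$ of $L(x)$ satisfies $u^k = \epsilon$. Thus $x \in Z$, and so $\Theta(x) = x$. Taking $\epsilon = 0$ shows that $\Theta$ is an h.s.o.p., and taking $\epsilon = 1$ shows that its fixed set is $Z$.

We must show that each $x_0 \in Z$ is simple. Let $P(u) = u^{k+1} - u$, whose roots are simple and form the set $S$. The functions $q_m = \tr P(L)^m$ for $1 \leq m \leq n$ have the finite set $Z$ as their common zero set. Near $x_0$ the matrix $P'(L)$ is invertible, so we may consider the holomorphic vector field
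\[
\eta(x) = P'(L)^{-1}(\Theta(x) - x) = P'(L)^{-1}(L^k - 1)x.
\]
At each point $P'(L)^{-1}$ is a polynomial in $L$, so Lemma~\ref{motion} gives $\eta(q_m) = hm\, q_m$.

Choose a small closed ball $D$ about $x_0$ containing no other point of $Z$. Let $\delta > 0$ be the minimum of $\|q\| = \|(q_1, \dots, q_n)\|$ on its boundary. Along the flow $F_\tau$ of $-\eta$, the norm $\|q\|$ decays at least as fast as $e^{-h\tau}$. Trajectories starting in the neighborhood $\{x \in D : \|q(x)\| < \delta\}$ of $x_0$ therefore stay in $D$, and converge uniformly to $x_0$ as $\tau \to +\infty$. The maps $F_\tau$ are holomorphic, so Cauchy's estimates give
\[
\exp(-\tau\, d\eta_{x_0}) = (dF_\tau)_{x_0} \longrightarrow 0.
\]
Hence $d\eta_{x_0} = P'(L(x_0))^{-1}(d\Theta_{x_0} - I)$ has no kernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniform}]
Propositions~\ref{bijection} and \ref{locus} establish the Intermediate Conjecture for $W$ and $k$. Apply Theorem~\ref{equivalence}.
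\end{proof}

\end{document}
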